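# Universal torsors over rational surfaces need not be stably rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colliot-Thélène and Sansuc conjectured that a universal torsor over a geometrically rational surface is rational as soon as it has a rational point. We disprove this. Over every number field we construct a del Pezzo surface of degree 2 with a universal torsor that has a rational point and non-constant unramified $H^3$. We also construct a geometrically rational surface over $\mathbb Q(s,t)$ with infinitely many rational points that are rationally equivalent but pairwise not $R$-equivalent.

## 1. Introduction

Let $X$ be a smooth projective geometrically rational surface over a field $k$ of characteristic $0$. Let $S$ be the torus with character group $\operatorname{Pic}\bar X$. A *universal torsor* is an $S$-torsor $\mathcal T\to X$ whose type $\hat S\to\operatorname{Pic}\bar X$ is the identity. The following is one of the basic hypotheses of descent theory [CTS87, §2.8]; see also [CT19, Cao18, TZ26].

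**Conjecture (Colliot-Thélène–Sansuc).** If $\mathcal T(k)\neq\emptyset$, then $\mathcal T$ is $k$-rational.

Recall that *$R$-equivalence* on $X(k)$ is generated by $\psi(0)\sim\psi(\infty)$ for $k$-morphisms $\psi:\mathbb P^1\to X$. The conjecture would give positive answers to two further questions.

- Is $X(k)/R\to CH_0(X)$ injective?
- Is $X(k)/R$ finite when $k$ is finitely generated over $\mathbb Q$?

### Previous results

The conjecture holds for del Pezzo surfaces of degree at least 5, for Châtelet surfaces [CTSS87], and for conic bundles with four degenerate geometric fibres [CTSk87]. Tschinkel and Zhang recently proved it for all del Pezzo surfaces of degree 4 [TZ26].

The unramified $H^1$ and $H^2$ of $\mathcal T$ are always constant. Cao [Cao18] studied the next invariant, $H^3_{\rm nr}(k(\mathcal T)/k,\mathbb Q/\mathbb Z(2))$ modulo constants. He showed that it vanishes for generalized Châtelet surfaces and is 2-primary for del Pezzo surfaces of degree at least 2.

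The map $X(k)/R\to CH_0(X)$ is injective for conic bundles with at most five degenerate geometric fibres [CTC79]. If $k$ is finitely generated over $\mathbb Q$, its image is always finite [CT83]. Kollár [Ko04] found rationally connected varieties of higher dimension with infinitely many $R$-equivalence classes over formally real fields such as $\mathbb Q(t)$. Finiteness for rationally connected varieties over $\mathbb C(s,t)$ and $\mathbb C((s))((t))$ is asked in [CT11, §10].

To my knowledge, no counterexample to the conjecture or to the two questions above was known.

### New results

**Theorem A.** *Let $k$ be a field of characteristic $0$ with a discrete valuation whose residue field contains a non-square and has characteristic different from $2,3,5,7$. There are a del Pezzo surface $X$ of degree $2$ over $k$ and a universal torsor $\mathcal T\to X$ with $\mathcal T(k)\ne\emptyset$ such that:*

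1. *$H^3_{\rm nr}(k(\mathcal T)/k,\mathbb Z/2)$ contains a non-constant class, which stays non-constant with coefficients $\mathbb Q/\mathbb Z(2)$. Hence $\mathcal T$ is not stably rational, or even retract rational, and its smooth compactifications are not universally $CH_0$-trivial.*
2. *Over some field extension of $k$, the surface has two rational points that are rationally equivalent but not $R$-equivalent.*

*Over $\mathbb Q$ one can take the surface in $\mathbb P(1,1,1,2)$ given by*
$$T_3^2=(T_0^2+5T_1^2-55T_2^2)^2-16(T_1^2-28T_2^2)(T_1^2-7T_2^2).\tag{1}$$

The hypothesis holds for every field finitely generated over $\mathbb Q$ (extend a $p$-adic Gauss valuation). It also holds for $p$-adic fields with $p\ge 11$, for $\mathbb R(t)$ and for $\mathbb C(s,t)$.

**Theorem B.** *Let $k$ be a field with a valuation $v$ of residue characteristic $0$ and value group $\Gamma$. Let $s,t\in k^*$ be such that $v(s)>0$ and $v(s),v(t)$ are linearly independent in $\Gamma/2\Gamma$. Put $f(x)=x-2x^4$, and let $X$ be the smooth projective conic bundle with affine equation*
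$$y^2-f(x)z^2=t\,(s-f(x)).\tag{2}$$
*Then $X(k)$ contains infinitely many points that are all rationally equivalent and pairwise not $R$-equivalent. They lift to a single universal torsor, which is not stably rational. If $\mathbb C\subset k$ and $v$ is trivial on $\mathbb C$, there are uncountably many such points.*

Theorem B applies to $\mathbb C((s))((t))$ and to the function field of any variety of dimension at least 2 in characteristic $0$. In particular it applies to $\mathbb Q(s,t)$ and $\mathbb C(s,t)$.

### Method

The proof of Theorem A resembles the strategy that Kollár uses for symmetric powers of Severi–Brauer varieties [Ko16], a form of the no-name method. Two varieties are compared through a third one that fibres over both, using the fact that a Severi–Brauer variety with a point is a projective space. Stable birational types are then separated by passing to a field over which a suitable Brauer class survives.

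Here the comparison replaces $\mathcal T$ by a fibre product of conics. This model goes back to [CTS87, §2.6]. Our unramified class on it is modelled on those of Colliot-Thélène and Ojanguren [CTO89].

The main new point, in both theorems, is to place degenerate fibres with different splitting fields $v$-adically close to each other. The extra fibres make the ramification data that of a conic bundle, while imposing no additional condition on the points we test.

## 2. Standard facts

Write $H^i(F)=H^i(F,\mathbb Z/2)$, and write $(a_1,\dots,a_i)$ for the cup product of square classes. We identify $H^2(F)$ with $\operatorname{Br}(F)[2]$. Let $N_d(F)$ be the group of nonzero values of $y^2-dz^2$ on $F$. Then $(d,a)=0$ if and only if $a\in N_d(F)$.

For a discrete valuation $\nu$ of residue characteristic $\neq2$ and units $u_j$, the residue map satisfies
$$\partial_\nu(a,u_2,\dots,u_i)=\nu(a)\,(\bar u_2,\dots,\bar u_i).$$
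The group $H^i_{\rm nr}(F/k)$ consists of the classes killed by $\partial_\nu$ for all $\nu$ trivial on $k$.

We use the following facts. The ground field $k$ has characteristic $0$.

**(F1)** On a smooth integral $k$-variety $Y$, the group $\operatorname{Br}Y$ is the subgroup of $\operatorname{Br}k(Y)$ of classes without residues along divisors. We have $\operatorname{Br}\mathbb A^2_k=\operatorname{Br}\mathbb P^1_k=\operatorname{Br}k$. A class in $H^i_{\text{ét}}(Y,\mu_n^{\otimes j})$ that vanishes at the generic point vanishes at every point of $Y(F)$, for every field $F\supset k$. See [CT95].

**(F2)** If a smooth projective $k$-variety is retract rational or universally $CH_0$-trivial, its unramified cohomology is constant [Me08].

**(F3)** For a smooth conic $C$ over any field $F$, the kernel of $\operatorname{Br}F\to\operatorname{Br}F(C)$ is generated by the class of $C$ (Witt, Amitsur; [GS06, §5.4]).

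**(F4)** Let $X$ be as in §1 and let $P_0\in X(k)$. For each $k$-torus $S'$ and each Galois-equivariant map $\hat S'\to\operatorname{Pic}\bar X$, there is a torsor of that type with trivial fibre over $P_0$. It is unique up to isomorphism [CTS87, §2].

**(F5)** Evaluation of a universal torsor defines a homomorphism $CH_0(X)\to H^1(k,S)$ [CTS77, CTS81]. If $X(k)\ne\emptyset$, it is injective on classes of degree zero [CT83]. The injectivity is used only for Theorem A(2).

## 3. The double fibration

Let $\pi:X\to\mathbb P^1_k$ be a *conic bundle*: $X$ is a smooth projective surface, and each geometric fibre is a smooth conic or a pair of distinct lines. Assume that at least one fibre is singular. Let $P_0\in X(k)$ lie on a smooth fibre, and choose $\xi^0\in k^2\setminus\{0\}$ over $\pi(P_0)$.

Let $e_i$ be the closed points of $\mathbb P^1$ with singular fibre, and let $k_i$ be their residue fields. The two lines over $e_i$ define a quadratic étale algebra $L_i=k_i[\sqrt{d_i}]$. Let $\ell_i$ be the linear form over $k_i$ that vanishes at the tautological $k_i$-point of $e_i$ and satisfies $\ell_i(\xi^0)=1$. Define
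$$W=\Big\{(\xi,(w_i))\in\mathbb A^2\times\prod_iR_{L_i/k}\mathbb G_m\ :\ N_{L_i/k_i}(w_i)=\ell_i(\xi)\text{ for all }i\Big\}.$$
This variety is smooth and geometrically integral. It has the $k$-point $\omega_0=(\xi^0,(1))$.

**Proposition 1.** *Let $\mathcal T$ be the universal torsor with trivial fibre over $P_0$. Then $\mathcal T$ is birational to $W\times\mathbb P^2$. Moreover, for any field $F\supset k$ and any $\omega\in W(F)$, some point of $\mathcal T(F)$ has the same image in $\mathbb P^1$ as $\omega$.*

*Proof.* We compare both varieties with $Y=W\times_{\mathbb P^1}X$.

*Comparison with $\mathcal T$.* Let $M\subset\operatorname{Pic}\bar X$ be generated by the fibre class $\Phi$ and the components $D,D'$ of the singular geometric fibres. The relations among these generators are generated by $D+D'=\Phi$, and $\operatorname{Pic}\bar X/M=\mathbb Z$. So there is an exact sequence $1\to\mathbb G_m\to S\to S'\to1$, where
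$$S'=\{(\lambda,(w_i)) : N_{L_i/k_i}(w_i)=\lambda\text{ for all }i\}.$$
The quotient $\mathcal T'=\mathcal T/\mathbb G_m$ is the $S'$-torsor of type $M\hookrightarrow\operatorname{Pic}\bar X$ that is trivial over $P_0$. By Hilbert 90, $\mathcal T$ is birational to $\mathcal T'\times\mathbb P^1$, and $\mathcal T(F)\to\mathcal T'(F)$ is onto.

For each singular geometric fibre $D+D'$, the corresponding conjugate $\ell$ of some $\ell_i$ gives an isomorphism $\pi^*\mathcal O(-1)\to\mathcal O(-D-D')$. Consider tuples $(P,\xi,(w_D))$, where $P\in\bar X$ and $\xi,w_D$ are nonzero vectors in the fibres at $P$ of $\pi^*\mathcal O(-1)$ and $\mathcal O(-D)$, subject to $w_D\otimes w_{D'}=\ell(\xi)$.

This construction is Galois equivariant, so it defines an $S'$-torsor over $X$. Its type is the inclusion of $M$ up to sign, and the sign does not affect the underlying $X$-scheme. Away from the singular fibres we have $\mathcal O(-D)=\mathcal O$, so there the torsor is $Y$. It contains the point $(\omega_0,P_0)$. By (F4), $Y$ is therefore an open subset of $\mathcal T'$.

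*Comparison with $W$.* The projection $Y\to W$ is a smooth family of conics. Let $Q\in\operatorname{Br}k(\mathbb P^1)$ be the class of the generic fibre of $\pi$. It has residue $d_i$ at $e_i$ and no other residues. In $\operatorname{Br}k(\mathbb A^2)$ we have
$$Q=\sum_i\operatorname{cores}_{k_i/k}\big(d_i,\ell_i(\xi)\big).$$
Indeed, the two sides have the same residues on $\mathbb A^2$, and both vanish at $\xi^0$.

Each $\ell_i(\xi)$ becomes a norm from $L_i$ on $W$, so $Q$ vanishes over $k(W)$. Thus $Y$ is birational to $W\times\mathbb P^1$. By (F1), the conic over every $\omega\in W(F)$ is split, so $Y(F)\to W(F)$ is onto. Both assertions follow. ∎

## 4. Proof of Theorem A

### 4.1. An unramified class

Let $s,t,\alpha,\beta\in k^*$ with $\alpha^2\ne\beta^2$, and put
$$g(x)=(x-\alpha^2)(x-\beta^2).$$

**Lemma 2.** *Let $K\supset k$ be a field, and let $x,m,n,y,z\in K$ satisfy*
$$x=m^2-sn^2,\qquad g(x)=y^2-tz^2 .$$
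*Assume that $h=x+\alpha\beta-(\alpha+\beta)m$ is nonzero. Then $(s,t,h)\in H^3_{\rm nr}(K/k)$.*

*Proof.* Let $\nu$ be a discrete valuation of $K$ that is trivial on $k$. The residue of $(s,t,h)$ is $\nu(h)\cdot(s,t)$. We may therefore assume that $(s,t)\ne0$ over the residue field, and we must show that $\nu(h)$ is even.

The form $\langle1,-s,-t\rangle$ is then anisotropic over the residue field. Hence, for all $A,B,C\in K$,
$$\nu(A^2-sB^2-tC^2)=2\min\{\nu(A),\nu(B),\nu(C)\}.\tag{3}$$

Suppose that $\nu(x)<0$. By (3), $\nu(x)$ is even and $\nu(m)\ge\nu(x)/2>\nu(x)$. So $\nu(h)=\nu(x)$ is even.

Suppose that $\nu(x)\ge0$. By (3), the elements $m,n,y,z$ are integral. So $h$ is integral, and we may assume $\nu(h)>0$. Put $h'=h+2(\alpha+\beta)m$. The identity $(x+\alpha\beta)^2-(\alpha+\beta)^2x=g(x)$ gives
$$hh'=y^2-s(\alpha+\beta)^2n^2-tz^2.\tag{4}$$
By (3) and (4), $\bar y=\bar z=\bar n=0$. Hence $g(\bar x)=0$, and so $\bar m^2=\bar x\ne0$. Thus $h'$ is a unit. Then $\nu(h)=\nu(hh')$, which is even by (3) and (4). ∎

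### 4.2. The surfaces

Let $v$ be a discrete valuation on $k$, with ring $\mathcal O$ and residue field $\kappa$ of characteristic $\ne2$. We use the following data:

- a uniformizer $s$;
- a unit $t$ whose reduction is not a square;
- units $\alpha,\beta,r$ such that $\bar\alpha^2,\bar\beta^2,\bar r^2$ are pairwise distinct;
- a polynomial $c(x)=c_2x^2+c_1x+c_0$.

With $g$ as above, call the data *admissible* if:

**(a)** $c_0,c_2\in s\,\mathcal O^{*2}$, $c_1\in\mathcal O^*$, and $c_0\ne\alpha^2\beta^2c_2$;

**(b)** $c(\alpha^2)$ and $c(\beta^2)$ lie in $k^{*2}$;

**(c)** $g(r^2)\in N_t(k)$, and the conic $tr^2T_0^2+g(r^2)T_1^2=c(r^2)T_2^2$ has a $k$-point.

Given admissible data, define $X\subset\mathbb P^1\times\mathbb P^2$ by
$$t\,x\,T_0^2+g(x)\,T_1^2=c(x)\,T_2^2.\tag{5}$$
Here $x=\xi_1/\xi_2$, and $x,g,c$ are homogenized to binary quadratic forms in $\xi_1,\xi_2$.

The determinant of (5) vanishes at $0,\infty,\alpha^2,\beta^2$ and at the two roots of $c$. The discriminant of $c$ is a unit, so by (a) and (b) these six points are distinct. Hence $X$ is a smooth conic bundle.

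By (a), the polynomials $x,g,c$ are linearly independent. The projection $X\to\mathbb P^2$ is therefore finite of degree 2. By adjunction, $-K_X$ is the pullback of $\mathcal O(1)$. Thus $X$ is a del Pezzo surface of degree 2.

**Lemma 3.** *Admissible data exist under the hypotheses of Theorem A. The surface (1) comes from admissible data for the $7$-adic valuation on $\mathbb Q$.*

*Proof.* In general, take any uniformizer $s$, take $(\alpha,\beta,r)=(3,4,5)$, and put
$$c(x)=9s\,x^2+(1-125s+196s^2)\,x+144s .$$
Condition (a) is clear. Condition (b) holds because
$$c(9)=9(1-14s)^2,\qquad c(16)=16(1+14s)^2.$$

Choose a non-square $\theta\in\kappa$ with $\theta\neq-1$; if $-1$ is a non-square, take $-4$. Let $\eta\in\mathcal O$ lift $(1-\theta)/(1+\theta)$, and put $t=c(25)/25-\eta^2$. Then
$$\bar t=1-\bar\eta^2=4\theta/(1+\theta)^2$$
is a non-square. We have $g(25)=12^2$, and the conic in (c) contains $(1:5\eta/12:1)$.

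Over $\mathbb Q$, take
$$s=7,\quad t=-1,\quad(\alpha,\beta,r)=(1,2,3),\quad c(x)=28x^2-55x+28 .$$
Condition (a) is clear. We have $c(1)=1$, $c(4)=16^2$, $g(9)=6^2+2^2$ and $c(9)=1801$. The conic $-9T_0^2+40T_1^2=1801T_2^2$ contains $(22:17:2)$. The discriminant of (5) with respect to $x$ is the right-hand side of (1). ∎

Fix admissible data. By (c), there is a point $P_0\in X(k)$ over $x=r^2$. Let $\mathcal T$ be the universal torsor with trivial fibre over $P_0$. In particular, $\mathcal T(k)\ne\emptyset$.

Form $W$ as in §3, with $\xi^0=(r^2,1)$. By (a) and (b), the classes $d_i$ at $0,\infty,\alpha^2,\beta^2$ are $s,s,t,t$. So the equations of $W$ include
$$N(w_1)=\frac{\xi_1}{r^2},\quad N(w_2)=\xi_2,\quad N(w_3)=\frac{\xi_1-\alpha^2\xi_2}{r^2-\alpha^2},\quad N(w_4)=\frac{\xi_1-\beta^2\xi_2}{r^2-\beta^2}.\tag{6}$$
The first two norms are from $k(\sqrt s)$ and the last two are from $k(\sqrt t)$. The remaining equations come from the roots of $c$.

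Define regular functions $m,n$ on $W$ by $m+n\sqrt s=rw_1/w_2$. Then $x=m^2-sn^2$. By (c),
$$g(x)=g(r^2)\,N(w_3w_4)/\xi_2^2\in N_t(k(W)).$$
Let $h=x+\alpha\beta-(\alpha+\beta)m$. We have
$$h(\omega_0)=(r-\alpha)(r-\beta)\neq0 .$$
The class
$$\gamma=(s,t,h)$$
is defined on the open set $\{h\ne0\}\subset W$. By Lemma 2 it lies in $H^3_{\rm nr}(k(W)/k)$.

### 4.3. The class is not constant

**Proposition 4.** *There are a complete discretely valued field $F\supset k$, an element $a\in F^*$, and a point $\omega\in W(F)$ such that*
$$x(\omega)=a^2,\quad m(\omega)=a,\quad h(\omega)\neq 0,\quad\text{and}\quad\gamma(\omega)\ne\gamma(\omega_0)\ \text{ in }H^3(F).$$

*Proof.* Let $a,z_3,z_4$ be indeterminates. Complete $k(a,z_3,z_4)$ for the Gauss extension of $v$. Let $F$ be obtained from this completion by adjoining $y_3,y_4$ with
$$y_3^2-tz_3^2=\frac{a^2-\alpha^2}{r^2-\alpha^2},\qquad y_4^2-tz_4^2=\frac{a^2-\beta^2}{r^2-\beta^2}.\tag{7}$$
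This extension is unramified, so $s$ is a uniformizer of $F$. The residue field $\Lambda$ of $F$ is the function field of the product of the two smooth conics over $\kappa(a)$ obtained by reducing (7).

Set
$$\xi=(a^2,1),\quad w_1=a/r,\quad w_2=1,\quad w_3=y_3+z_3\sqrt t,\quad w_4=y_4+z_4\sqrt t .$$
This solves (6).

By (a) and Hensel's lemma, $c$ factors over $F$ as a unit times $(x-\delta)(1-\delta'x)$, with $\delta,\delta'$ in the maximal ideal. Over $F$, the remaining equations of $W$ ask that
$$\frac{a^2-\delta}{r^2-\delta}\qquad\text{and}\qquad\frac{1-\delta'a^2}{1-\delta'r^2}$$
be norms from certain quadratic étale $F$-algebras. Both elements are units with square reduction. They are therefore squares in $F$, and hence norms.

We obtain $\omega\in W(F)$ with $x(\omega)=a^2$, $m(\omega)=a$ and $h(\omega)=(a-\alpha)(a-\beta)$.

The residue of $\gamma(\omega)-\gamma(\omega_0)$ for the valuation of $F$ is the image in $\operatorname{Br}\Lambda$ of
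$$\mathcal A=\Big(\bar t,\ \frac{(a-\bar\alpha)(a-\bar\beta)}{(\bar r-\bar\alpha)(\bar r-\bar\beta)}\Big)\in\operatorname{Br}\kappa(a).$$
By (F3), applied twice, the kernel of $\operatorname{Br}\kappa(a)\to\operatorname{Br}\Lambda$ is generated by
$$\Big(\bar t,\ \frac{a^2-\bar\alpha^2}{\bar r^2-\bar\alpha^2}\Big)\qquad\text{and}\qquad\Big(\bar t,\ \frac{a^2-\bar\beta^2}{\bar r^2-\bar\beta^2}\Big).$$
Every element of this kernel has the same residue in $\kappa^*/\kappa^{*2}$ at $a=\bar\alpha$ as at $a=-\bar\alpha$. But $\mathcal A$ has the nontrivial residue $\bar t$ at $\bar\alpha$ and trivial residue at $-\bar\alpha$. So $\mathcal A$ is nonzero in $\operatorname{Br}\Lambda$. ∎

**Proof of Theorem A(1).** If $\gamma\in H^3(k(W))$ came from $H^3(k)$, then (F1) would give $\gamma(\omega)=\gamma(\omega_0)$. So $\gamma$ is not constant.

The map $H^3(F)\to H^3(F,\mathbb Q/\mathbb Z(2))$ is injective by the Merkurjev–Suslin theorem. The same argument therefore works with these coefficients.

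By Proposition 1, $k(\mathcal T)$ is purely transcendental over $k(W)$. So $\gamma$ remains unramified and non-constant on $\mathcal T$. The remaining assertions follow from (F2). ∎

**Proof of Theorem A(2).** By Proposition 1 there is a point $P\in X(F)$ over $x=a^2$ that lifts to $\mathcal T(F)$. By (F5), $P$ and $P_0$ are rationally equivalent on $X_F$.

Suppose they are $R$-equivalent. Over a large field, such as the complete field $F$, two $R$-equivalent points of a smooth projective separably rationally connected variety are joined by a single rational curve [Ko04, Theorem 23]. So there is $\psi:\mathbb P^1_F\to X_F$ with $\psi(0)=P_0$ and $\psi(\infty)=P$. Write $x(u)=\pi\psi(u)$.

The components of the fibres over $0,\infty$ are defined over $k(\sqrt s)$, and those over $\alpha^2,\beta^2$ are defined over $k(\sqrt t)$. Hence $(s,x)$ and $(t,g(x))$ have no residues on $X$ and lie in $\operatorname{Br}X$. Both vanish at $P_0$, so their pullbacks to $\mathbb P^1_F$ vanish. Thus
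$$x(u)\in N_s(F(u)),\qquad g(x(u))\in N_t(F(u)).$$

The conic $m^2-sn^2=x(u)$ is rational over $F(u)$, so it satisfies weak approximation. Choose a solution $(m,n)$ that specializes to $(r,0)$ at $u=0$ and to $(a,0)$ at $u=\infty$.

By Lemma 2, the resulting class $(s,t,h(u))$ lies in $H^3_{\rm nr}(F(u)/F)=H^3(F)$. Its values at $0$ and $\infty$ are therefore equal. These values are $\gamma(\omega_0)$ and $\gamma(\omega)$, which contradicts Proposition 4. ∎

**Corollary 5.** *Over the same fields, the conjecture fails for some del Pezzo surface of degree $1$.*

*Proof.* A conic bundle with a rational point and at most seven degenerate geometric fibres is unirational [KM17]. So $X(k)$ is Zariski dense, and blowing up a general $k$-point gives a del Pezzo surface $X'$ of degree 1. We have $\operatorname{Pic}\bar X'=\operatorname{Pic}\bar X\oplus\mathbb Z$. Hence the universal torsor over $X'$ that is trivial over $P_0$ is birational to $\mathcal T\times\mathbb G_m$. ∎

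## 5. Proof of Theorem B

Now $v$ is as in Theorem B, with ring $\mathcal O$ and residue field $\kappa$.

### 5.1. Gauss valuations

For $\varepsilon\in\Gamma_{\mathbb Q}=\Gamma\otimes\mathbb Q$, let $v_\varepsilon$ be the valuation on $k(u)$ given by
$$v_\varepsilon\Big(\sum a_iu^i\Big)=\min_i\big(v(a_i)+i\varepsilon\big).$$
Its value group is $\Gamma+\mathbb Z\varepsilon$. Let $q$ be the order of $\varepsilon$ modulo $\Gamma$, and choose $b\in k$ with $v(b)=q\varepsilon$. The residue field of $v_\varepsilon$ is the rational function field $\kappa(\tau)$, where $\tau$ is the reduction of $u^q/b$.

**Lemma 6.** *Let $\varphi\in k(u)$. Suppose that $\varphi(0),\varphi(\infty)\in\mathbb P^1(k)$ have different reductions in $\mathbb P^1(\kappa)$. Then, for some $\varepsilon$, the function $\varphi$ is a $v_\varepsilon$-unit with non-constant reduction in $\kappa(\tau)$.*

*Proof.* The hypothesis and the conclusion are unchanged if we compose $\varphi$ with an element of $GL_2(\mathcal O)$. So assume $\varphi(0)=0$ and $\varphi(\infty)=\infty$. Write $\varphi=A/B$, with polynomials satisfying $A(0)=0\ne B(0)$ and $\deg A>\deg B$.

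The function $\Delta(\varepsilon)=v_\varepsilon(A)-v_\varepsilon(B)$ is negative for $\varepsilon\ll0$ and positive for $\varepsilon\gg0$. Choose a finite increasing sequence in $\Gamma_{\mathbb Q}$ that starts where $\Delta<0$, ends where $\Delta>0$, and includes every $\varepsilon$ at which two monomials of $A$, or two monomials of $B$, have the same value. It has consecutive terms $\varepsilon_1<\varepsilon_2$ with
$$\Delta(\varepsilon_1)<0\le\Delta(\varepsilon_2).$$

On $[\varepsilon_1,\varepsilon_2]$, the minima defining $v_\varepsilon(A)$ and $v_\varepsilon(B)$ are attained by fixed monomials $a_iu^i$ and $b_ju^j$. In the interior they are attained by no others. So $\Delta$ is affine on this interval, with slope $i-j>0$. Since $\Gamma_{\mathbb Q}$ is divisible, $\Delta$ has a zero $\varepsilon\in(\varepsilon_1,\varepsilon_2]$.

At this $\varepsilon$, the integers $i$ and $j$ are the largest degrees attaining the respective minima. The reductions of $A/(b_ju^j)$ and $B/(b_ju^j)$ are thus nonzero Laurent polynomials in $\tau$, of top degrees $(i-j)/q>0$ and $0$. Their quotient is not constant. ∎

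### 5.2. An invariant of $R$-equivalence

Over $\mathbb A^1$, the surface $X$ is given by
$$T_0^2-f(x)T_1^2=t(s-f(x))T_2^2 .$$
The polynomials $f$ and $f-s$ are coprime and separable of degree 4. So this extends to a conic bundle $\pi:X\to\mathbb P^1$ with eight degenerate geometric fibres and a smooth fibre at infinity.

The identity $(A,B)=(A+B,-AB)$, applied to $A=f$ and $B=s-f$, gives
$$\big(f,\ t(s-f)\big)=(st,f)+(s,f-s)\quad\text{in }\operatorname{Br}k(x).$$
The left side is the class of the generic fibre of $\pi$. So in $\operatorname{Br}k(X)$ we can define
$$\mathcal B=(st,f)=(s,f-s).\tag{8}$$

Along a divisor where $x$ has a pole, $f$ has even order. Along any other divisor, one of $f$ and $f-s$ is a unit. So $\mathcal B\in\operatorname{Br}X$. The set
$$X(k)_0=\{P\in X(k):\mathcal B(P)=0\}$$
is a union of $R$-equivalence classes, because $\operatorname{Br}\mathbb P^1_k=\operatorname{Br}k$.

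Let $\rho(P)\in\mathbb P^1(\kappa)$ be the reduction of $\pi(P)$.

**Proposition 7.** *The map $\rho$ is constant on each $R$-equivalence class in $X(k)_0$.*

*Proof.* Otherwise there is $\psi:\mathbb P^1_k\to X$ with $\psi(0)\in X(k)_0$ and $\rho(\psi(0))\neq\rho(\psi(\infty))$. Put $\varphi=\pi\psi$, a non-constant element of $k(u)$. The class $\psi^*\mathcal B$ is constant, hence zero. By (8),
$$f(\varphi)\in N_{st}(k(u)),\qquad f(\varphi)-s\in N_s(k(u)).\tag{9}$$

Choose $v_\varepsilon$ as in Lemma 6, and let $\Gamma'$ be its value group. Both elements in (9) are $v_\varepsilon$-units with reduction $f(\bar\varphi)$.

The values $v(s)$ and $v(st)$ cannot both lie in $2\Gamma'$. If they did, their halves would generate a copy of $(\mathbb Z/2)^2$ in the cyclic group $\Gamma'/\Gamma$. Choose $d\in\{s,st\}$ with $v(d)\notin2\Gamma'$.

By (9), some unit with reduction $f(\bar\varphi)$ has the form $y^2-dz^2$ with $y,z\in k(u)$. The terms $y^2$ and $dz^2$ have different values, and $dz^2$ is not a unit. So $y$ is a unit and $v_\varepsilon(dz^2)>0$. Reducing gives
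$$f(\bar\varphi)=\bar y^2\quad\text{in }\kappa(\tau).$$
Since $\bar\varphi$ is not constant, this defines a non-constant map from $\mathbb P^1_\kappa$ to the genus one curve $m^2=f(x)$. That is impossible. ∎

### 5.3. The points

Let $E/\mathbb Q$ be the smooth projective curve $m^2=f(x)$, with origin $o=(0,0)$. Negation on $E$ is $m\mapsto-m$. The substitution $U=1/x$, $V=m/x^2$ identifies $E$ with $V^2=U^3-2$. On this curve $(3,5)$ has infinite order, by Nagell–Lutz. So $E(\mathbb Q)$ is infinite.

The formula $(T_0:T_1:T_2)=(m:1:0)$ defines a morphism $\sigma:E_k\to X$ over $\mathbb P^1$. We have $\sigma^*\mathcal B=(st,m^2)=0$, so $\sigma(E(k))\subset X(k)_0$.

Let $e\in E(\mathbb Q)$ satisfy $x(e)\ne\infty$ and $m(e)\ne0$, and put $P_e=\sigma(2e)$. Since $f(x(e))$ is a nonzero square and $s$ is not a square, the fibre of $\pi$ over $x(e)$ is smooth. It contains the rational points $\sigma(e)$ and $\sigma(-e)$. So it is a projective line, and these two points are rationally equivalent.

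The divisors $[2e]+[-e]$ and $[o]+[e]$ lie in the same fibre of $\operatorname{Sym}^2E\to\operatorname{Pic}^2E$. This fibre is a Severi–Brauer curve with a point, hence a projective line. Pushing forward by $\sigma$ gives
$$[P_e]+[\sigma(-e)]=[\sigma(o)]+[\sigma(e)]\quad\text{in }CH_0(X).$$
Thus every $P_e$ is rationally equivalent to $\sigma(o)$.

On the other hand, $v$ is trivial on $\mathbb Q$, so $\rho(P_e)=x(2e)$. The map $e\mapsto x(2e)$ has finite fibres. By Proposition 7, the points $P_e$ represent infinitely many $R$-equivalence classes. If $v$ is trivial on a subfield $\mathbb C\subset k$, the same argument with $E(\mathbb C)$ gives uncountably many.

By (F5), all the $P_e$ lift to the universal torsor $\mathcal T$ with trivial fibre over $\sigma(o)$. Choose a smooth projective compactification $\mathcal T^c$ with a morphism to $X$ extending $\mathcal T\to X$. Then $\mathcal T^c(k)/R$ is infinite. This set is a stable birational invariant of smooth projective varieties in characteristic $0$ [CTS77]. So $\mathcal T$ is not stably rational. This proves Theorem B. ∎

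**Remark 8.** The proof shows that $P_e+\sigma(e)$ and $\sigma(o)+\sigma(e)$ are $R$-equivalent in $\operatorname{Sym}^2X$. So adding a point can identify distinct $R$-equivalence classes already in the second symmetric power.

**Remark 9.** For del Pezzo surfaces in characteristic $0$, the conjecture is true in degrees at least 4, by [TZ26] and the earlier results. It is false in degrees 1 and 2, by Theorem A and Corollary 5. We do not decide the case of cubic surfaces, nor the finiteness of $X(k)/R$ over number fields.
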